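\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\irr}{irr}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title[Minimal degree of morphisms from abelian varieties]{Minimal degree of morphisms from abelian varieties onto rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
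We determine, for every $g$, the smallest degree of a morphism from a complex abelian variety of dimension $g$ onto a rationally connected variety of the same dimension, with arbitrary singularities. It is $6^{\lfloor g/5\rfloor}$ times $1,2,3,4$ or $6$, according to the residue of $g$ modulo $5$. It is thus exponential, whereas the bounds coming from the degree of irrationality are linear.

The proof views the average over the fibers as a completely positive projection of a matrix algebra, and bounds the degree from below by the dimension of a commutant. It also shows that a ramified finite morphism from a simple abelian variety has degree at least $\binom{2g}{g}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and problem}

\subsubsection{Degree of irrationality.}
We work over $\CC$. The \textit{degree of irrationality} $\irr(X)$ of a variety $X$ of dimension $g$ is the least degree of a dominant rational map $X\dashrightarrow\PP^g$. It extends the gonality of curves to higher dimension. We refer to \cite{BDELU} and to the survey \cite{CM} for an overview.

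\subsubsection{The case of abelian varieties.}
Let $A$ be an abelian variety of dimension $g$. A. Alzati and G. P. Pirola \cite{AP} proved that $\irr(A)\geqslant g+1$. For a very general $A$ with $g\geqslant 3$, E. Colombo, O. Martin, J. C. Naranjo and G. P. Pirola \cite{CMNP} improved this to $(3g+1)/2$. For surfaces, after the work of O. Martin \cite{Mar} and others, the invariant has been computed in all cases by S. Huang, Z. Jiang and X. Yang \cite{HJY}.

The known upper bounds are much bigger. A product of elliptic curves has an obvious map of degree $2^g$, and F. Moretti and A. Rojas \cite{MR} obtained the same bound for all Jacobians. This leaves a basic question: does it take a degree exponential in $g$ to go from an abelian variety to a rational one?

\subsubsection{Morphisms.}
We study this question for maps that are defined everywhere on $A$. In exchange, the target $Y$ can be any projective variety of dimension $g$ which is \textit{rationally connected}, meaning that its resolutions are. This includes every birational model of $\PP^g$, however singular. A surjective morphism $f:A\to Y$ is automatically finite, because a nef and big line bundle on $A$ is ample. Normalizing $Y$ does not change the degree, so all targets are assumed to be normal. The problem is to find the minimal value of $\deg f$.

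\subsubsection{Smooth targets and Galois covers.}
Two families of such morphisms have received much attention. The first consists of those with $Y$ smooth. By the work of O. Debarre \cite{Deb}, J.-M. Hwang and N. Mok \cite{HM}, and J.-P. Demailly, J.-M. Hwang and T. Peternell \cite{DHP}, $Y$ is then a product of projective spaces $\PP^{n_i}$. Riemann-Roch gives $\deg f\geqslant\prod(n_i+1)!\geqslant 2^g$.

The second family consists of the quotients $A\to A/G$ by finite groups, whose birational geometry was studied by J. Koll\'ar and M. Larsen \cite{KL}. It shows that singular targets allow smaller degrees. For instance, if $E$ is the elliptic curve with an automorphism of order $6$, the quotient $E^5/\mu_6$ is rationally connected. For a morphism which is not Galois and has a singular target, we know of no bound in the literature beyond the linear ones.

\subsection{Results}

\subsubsection{The minimal degree.}
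Write $g=5q+r$ with $0\leqslant r\leqslant 4$, and set
$$\delta(g)=6^q c_r,\qquad\text{where }(c_0,c_1,c_2,c_3,c_4)=(1,2,3,4,6).$$
The values for $g\geqslant 1$ are $2,3,4,6,6,12,18,24,36,36,\dots$, and $\delta(g)\geqslant 6^{g/5}$. Our main result solves the problem in all dimensions.

\begin{theom}[\ref{theo-main}]
A morphism from an abelian variety of dimension $g$ onto a rationally connected projective variety of dimension $g$ has degree at least $\delta(g)$. For every $g$, this value is attained.
\end{theom}

\subsubsection{Bounds for a given abelian variety.}
The extremal examples have complex multiplication. For most abelian varieties the degree has to be bigger. If the simple isogeny factors of $A$, repeated according to their multiplicity, have dimensions $g_1,\dots,g_k$, we set
$$\beta(A)=\prod_{i=1}^k\binom{2g_i}{g_i}\geqslant 2^g.$$

\begin{theom}[\ref{theo-given}]
Assume that each simple factor of $A$ either has dimension at least $6$, or has an endomorphism algebra with totally real center. Then a finite morphism from $A$ onto a rationally connected projective variety has degree at least $\beta(A)$.
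\end{theom}

In particular, the degree is at least $\binom{2g}{g}$ for a very general polarized abelian variety or a very general Jacobian. Corollary \ref{coro-simple} gives the same bound for every ramified finite morphism from a simple abelian variety, with no assumption on the target.

\subsubsection{The averaging operator.}
Our main tool is the operator on $H^*(A,\CC)$ that averages a class over the fibers of $f$. The cohomology class of the underlying correspondence was already used in \cite{Mar} to obstruct maps of degree $3$ on abelian surfaces. Here we identify $H^*(A,\CC)$ with the algebra of endomorphisms of the space of holomorphic forms. The operator then becomes an average of conjugations, \textit{i.e.} a completely positive map.

This lets us use two ideas from operator algebras: the description of the fixed points of such a map as a commutant \cite{AGG,Kri}, and the bound on the index of a conditional expectation of M. Pimsner and S. Popa \cite{PP}. A first consequence is valid for any target.

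\begin{theom}[\ref{theo-betti}]
Every finite surjective morphism $f:A\to Y$ onto a normal projective variety satisfies
$$\deg f\cdot\dim H^*(Y,\CC)\geqslant 4^g.$$
\end{theom}

The ramification divisor produces reflections, which make the commutant big. When there is no ramification divisor, $Y$ is a quotient by a finite group, and we follow \cite{KL} in using the Reid-Tai criterion.

\subsubsection{Relation to rational maps.}
Our bounds apply to every map $A\dashrightarrow\PP^g$ that becomes a morphism on $A$ for some model of the target. This includes all Galois rational maps, since birational automorphisms of $A$ are regular. We do not prove an exponential lower bound for $\irr(A)$ itself, and that question remains open. Remark \ref{rem-rational} explains where finiteness is needed.

\subsection{Plan of the paper}

Section \ref{sec-tools} collects the linear algebra and the facts on finite groups that we need. Section \ref{sec-algebra} attaches a matrix algebra to a finite morphism. Sections \ref{sec-ramified} and \ref{sec-etale} each give an induction step, for morphisms with and without a ramification divisor. The last section combines them and provides the extremal examples.

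\section{A few elementary tools}\label{sec-tools}

\subsection{About the sequence $\delta$}

\begin{lem}\label{lem-delta}
The sequence $\delta$ is non-decreasing and satisfies $\delta(a+b)\leqslant\delta(a)\delta(b)$. In particular, $\delta(b)\leqslant 2^b$.
\end{lem}

\begin{proof}
Monotonicity is clear. As $\delta(0)=1$ and $\delta(a+5)=6\delta(a)$, we may assume that $1\leqslant a\leqslant b\leqslant 4$. For $a+b=2,\dots,8$, the smallest values of $\delta(a)\delta(b)$ are $4,6,8,12,16,24,36$. The corresponding values of $\delta(a+b)$ are $3,4,6,6,12,18,24$.
\end{proof}

\subsection{Averages of conjugations}

Let $\cF$ be a finite-dimensional Hermitian space, and let $a^\dagger$ denote the adjoint of $a\in\End\cF$. Let $(\Gamma,\nu)$ be a probability space and $K:\Gamma\to\End\cF$ a square-integrable map. We consider the linear map
$$T:\End\cF\longrightarrow\End\cF,\qquad T(a)=\int_\Gamma KaK^\dagger\,d\nu.$$
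Part (i) of the next lemma is the fixed point theorem of \cite{AGG,Kri}. Part (ii) is a finite-dimensional variant of the inequality of \cite{PP}. We include the proofs.

\begin{lem}\label{lem-index}
Assume that $T(1)=1$, that $T$ preserves the trace, that $T\circ T=T$, and that $K=1$ on a set of measure at least $1/d$. Let $\cB$ be the image of $T$, and let $\cA$ be the commutant of $\cB$.
\begin{enumerate}[label=(\roman*)]
\item The space $\cB$ consists of the endomorphisms that commute with $K$ almost everywhere. Both $\cB$ and $\cA$ are unital algebras stable under $\dagger$.
\item We have $\dim\cA\leqslant d$ and $(\dim\cF)^2\leqslant d\cdot\dim\cB$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) As $T$ is idempotent, $\cB$ is its space of fixed points. It is stable under $\dagger$ because $T(a^\dagger)=T(a)^\dagger$. If $a$ commutes with $K$ almost everywhere, then $T(a)=aT(1)=a$. Conversely, if $T(a)=a$, then
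$$\int_\Gamma\tr\big((aK-Ka)(aK-Ka)^\dagger\big)d\nu=\tr\big(aT(1)a^\dagger-aT(a^\dagger)-T(a)a^\dagger+T(aa^\dagger)\big)=0,$$
so that $aK=Ka$ almost everywhere. Hence $\cB$ is a unital algebra stable under $\dagger$, and so is its commutant.

(ii) By the structure theory of such algebras, there is an orthogonal decomposition $\cF=\bigoplus_\rho\CC^{n_\rho}\otimes\CC^{m_\rho}$ in which
$$\cA=\bigoplus_\rho\End(\CC^{n_\rho})\otimes 1\quad\text{ and }\quad\cB=\bigoplus_\rho 1\otimes\End(\CC^{m_\rho}).$$
Let $c\in\cB$ act by the scalar $n_\rho/m_\rho$ on the summand indexed by $\rho$. It is self-adjoint, and $\tr c=\sum n_\rho^2=\dim\cA$. We compute in two ways the trace of the linear map $\Psi:a\mapsto cT(a)c$ on $\End\cF$.
\begin{itemize}
\item The image of $\Psi$ lies in $\cB$, on which $\Psi(a)=cac$. Thus
$$\tr\Psi=\sum_\rho m_\rho^2(n_\rho/m_\rho)^2=\dim\cA.$$
\item The map $a\mapsto XaX^\dagger$ has trace $|\tr X|^2$. Keeping only the set where $K=1$, we get
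$$\tr\Psi=\int_\Gamma|\tr(cK)|^2d\nu\geqslant\frac{(\dim\cA)^2}{d}.$$
\end{itemize}
Therefore $\dim\cA\leqslant d$. By Cauchy-Schwarz, $(\dim\cF)^2=(\sum n_\rho m_\rho)^2\leqslant\dim\cA\cdot\dim\cB$, which gives the second inequality.
\end{proof}

\subsection{Lie algebras containing a rank one projector}

\begin{lem}\label{lem-projector}
Let $\fg\subset\End V$ be a complex Lie subalgebra, and assume that $V=\bigoplus_jV_j$ is a direct sum of irreducible $\fg$-modules. Let $r\in\fg$ be a projector of rank one. Then $r$ vanishes on all the summands but one, say $V_j$, and $\fg$ contains $\End V_j$, extended by zero on the other summands.
\end{lem}

\begin{proof}
The first claim holds because $r$ has rank one and preserves each summand. We can thus write $r=u\otimes\alpha$, with $u\in V_j$, $\alpha\in V_j^*$ and $\alpha(u)=1$. For $X\in\fg$, we have
$$[r,X]=rX(1-r)-(1-r)Xr,\qquad[r,[r,X]]=rX(1-r)+(1-r)Xr,$$
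and $rXr\in\CC r$. It follows that $Xr$ and $rX$ belong to $\fg$.

Let $W=\{w\in V_j:w\otimes\alpha\in\fg\}$, which contains $u$. For $w\in W$ and $X\in\fg$, the element
$$[X,w\otimes\alpha]\,r=Xw\otimes\alpha-\alpha(Xu)\,w\otimes\alpha$$
lies in $\fg$, so that $Xw\in W$. By irreducibility, $W=V_j$. The same argument in the irreducible module $V_j^*$ shows that $u\otimes\ell\in\fg$ for all $\ell\in V_j^*$. We conclude with the identity $[w\otimes\alpha,u\otimes\ell]=w\otimes\ell-\ell(w)r$.
\end{proof}

\subsection{Automorphisms of small age}

Let $Z$ be an abelian variety with Lie algebra $V$, and let $s$ be a group automorphism of $Z$ of finite order. Write its eigenvalues on $V$ as $e^{2i\pi a_j}$, with $0\leqslant a_j<1$. The \textit{age} of $s$ is $\sum a_j$. Automorphisms of age less than $1$ are studied in detail in \cite{KL}. We only need the following.

\begin{lem}\label{lem-age}
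Assume that $s$ has age less than $1$, and let $m\geqslant 1$. Let $P\subset V$ be the sum of the eigenspaces of $s$ for the eigenvalues $\lambda\neq 1$ with $\lambda^m=1$, and let $n=\dim P$. Then $n\leqslant 5$ and $m\geqslant\delta(n)$.
\end{lem}

\begin{proof}
We may assume that $n>0$ and that $a_1,\dots,a_n$ correspond to $P$. The action of $s$ on $H_1(Z,\CC)=V\oplus\overline V$ preserves a lattice. Its characteristic polynomial on $P\oplus\overline P$ is thus a product of cyclotomic polynomials, and its value at $1$ is a non-zero integer. This means that
$$\prod_{j=1}^n 2\sin(\pi a_j)\geqslant 1.$$
By concavity of $\log\sin$ on $(0,\pi)$, the mean $\bar a$ of $a_1,\dots,a_n$ satisfies $2\sin(\pi\bar a)\geqslant 1$. Hence $\bar a\geqslant 1/6$, and $n\leqslant 5$ since $n\bar a<1$.

Each of $a_1,\dots,a_n$ is at least $1/m$, so $m\geqslant n+1$. It remains to exclude $(n,m)=(4,5)$. In that case, each primitive fifth root of unity occurs twice on $P\oplus\overline P$. Two of the $a_j$ then lie in $\{\frac15,\frac45\}$ and two in $\{\frac25,\frac35\}$. The age is at least $\frac65$, a contradiction.
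\end{proof}

\begin{lem}\label{lem-group}
Let $N$ be a finite group of automorphisms of $Z$ generated by elements $s_1,\dots,s_l$ of age less than $1$, and let $W=\sum_j\im(s_j-1)\subset V$. Then $|N|\geqslant\delta(\dim W)$.
\end{lem}

\begin{proof}
Set $N_j=\langle s_1,\dots,s_j\rangle$ and $W_j=\sum_{i\leqslant j}\im(s_i-1)$. The group $N_j$ preserves $W_j$ and acts trivially on $V/W_j$. Let $m_j$ be the least positive integer such that $s_j^{m_j}\in N_{j-1}$. Then $[N_j:N_{j-1}]\geqslant m_j$ and $\im(s_j^{m_j}-1)\subset W_{j-1}$.

Let $P_j$ be the space attached to $(s_j,m_j)$ in Lemma \ref{lem-age}. We have
$$\im(s_j-1)=\im(s_j^{m_j}-1)\oplus P_j,$$
so that $\dim W_j-\dim W_{j-1}\leqslant\dim P_j$. Lemmas \ref{lem-age} and \ref{lem-delta} now give
$$|N|\geqslant\prod_jm_j\geqslant\prod_j\delta(\dim P_j)\geqslant\delta\Big(\sum_j\dim P_j\Big)\geqslant\delta(\dim W).$$
\end{proof}

\section{From a finite morphism to a matrix algebra}\label{sec-algebra}

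Until the end of Section \ref{sec-etale}, we fix an abelian variety $A$ of dimension $g$ with Lie algebra $V$, and a finite surjective morphism $f:A\to Y$ of degree $d$ onto a normal projective variety. Let $Z$ be the normalization of $Y$ in a Galois closure of $\CC(A)/\CC(Y)$, and let $G$ be the Galois group. Then $Y=Z/G$ and $A=Z/H$ for a subgroup $H$ of index $d$. We denote by $\pi:Z\to A$ the quotient map.

\subsection{Cohomology classes as matrices}

Let $L\in H^2(A,\CC)$ be the pull-back of an ample class on $Y$. We identify cohomology classes on $A$ with translation invariant forms. In this way, $L$ gives a Hermitian product on $V$, hence on the space $\cF=\bigwedge^*V^*$ of holomorphic forms, which has dimension $2^g$. We use the linear isomorphism
$$H^*(A,\CC)\simeq\End\cF,\qquad\omega\wedge\overline\eta\longmapsto\big(\xi\mapsto\langle\xi,\eta\rangle\,\omega\big).$$
From now on, the word \textit{algebra} refers to the composition in $\End\cF$, not to the cup product. Writing $L=\frac i2\sum dz_j\wedge d\bar z_j$ in orthonormal coordinates, we obtain the following dictionary.
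\begin{enumerate}[label=(\alph*)]
\item For $M\in\End V$, let $\widehat M\in\End\cF$ be the pull-back of holomorphic forms by $M$. The pull-back $M^*$ of all invariant forms is $a\mapsto\widehat Ma\widehat M^\dagger$.
\item The class $L^p$ is a non-zero multiple of the orthogonal projector onto $\bigwedge^pV^*$.
\item On $H^{p,p}(A)$, the trace is a non-zero multiple of $a\mapsto\int_Aa\wedge L^{g-p}$. It vanishes on $H^{p,q}(A)$ for $p\neq q$.
\end{enumerate}

\subsection{Averaging over the fibers}

Pull-back identifies $H^*(A,\CC)$ with $H^*(Z,\CC)^H$, and $H^*(Y,\CC)$ with $H^*(Z,\CC)^G$. The formula
$$\pi^*T(a)=\frac1{|G|}\sum_{\gamma\in G}\gamma^*\pi^*a$$
thus defines an idempotent endomorphism $T$ of $H^*(A,\CC)$. Its image is $\cB=f^*H^*(Y,\CC)\simeq H^*(Y,\CC)$. Let $\cA\subset\End\cF$ be the commutant of $\cB$.

Choose a smooth dense Zariski open subset of $Y$ over which $Z$ is \'etale, and let $U\subset A$ be its preimage. The set
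$$\Gamma=\{(x,x')\in U\times U:f(x)=f(x')\}$$
is a $d$-sheeted cover of $U$ through the first projection. Let $\nu$ be $1/d$ times the pull-back of the Haar probability measure of $A$. It is a probability measure with full support. As all tangent spaces of $A$ are identified with $V$, we have a continuous map
$$M:\Gamma\longrightarrow GL(V),\qquad M(x,x')=(df_{x'})^{-1}\circ df_x.$$
It is the identity on the diagonal, which has measure $1/d$.

\begin{prop}\label{prop-algebra}
The spaces $\cB$ and $\cA$ are unital subalgebras of $\End\cF$ stable under $\dagger$. The algebra $\cA$ contains $\widehat M(x,x')$ for every $(x,x')\in\Gamma$, and
$$\dim\cA\leqslant d.$$
\end{prop}

\begin{proof}
Let $a$ and $b$ be invariant forms of complementary degrees. By the definition of $T$,
\begin{equation}\label{eq-pairing}
\int_AT(a)\wedge b=\frac1{|G||H|}\sum_{\gamma\in G}\int_Z(\pi\gamma)^*a\wedge\pi^*b.
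\end{equation}
The integrands are smooth forms on a resolution of $Z$. The integrals thus converge absolutely and can be computed over $\pi^{-1}(U)$. For $z\in\pi^{-1}(x)$, the points $\pi(\gamma z)$ run $|H|$ times through $f^{-1}(f(x))$. The right-hand side is therefore equal to
$$\frac1d\int_{x\in U}\ \sum_{f(x')=f(x)}M(x,x')^*a\wedge b.$$
As $b$ is arbitrary, $M^*a$ is integrable on $\Gamma$ and, by (a),
$$T(a)=\int_\Gamma M^*a\,d\nu=\int_\Gamma\widehat Ma\widehat M^\dagger d\nu.$$
Taking $a=1\in\End\cF$ shows that $\widehat M$ is square-integrable.

All the powers of $L$ lie in $\cB$, so $T(1)=1$ by (b). Since the class $\pi^*L^{g-p}$ is $G$-invariant, \eqref{eq-pairing} gives $\int_AT(a)\wedge L^{g-p}=\int_Aa\wedge L^{g-p}$. As $T$ preserves bidegrees, it preserves the trace by (c). Lemma \ref{lem-index} therefore applies with $K=\widehat M$. It gives all the claims, using continuity to pass from almost every point of $\Gamma$ to every point.
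\end{proof}

\begin{theo}\label{theo-betti}
We have $d\cdot\dim H^*(Y,\CC)\geqslant 4^g$.
\end{theo}

\begin{proof}
This is the second inequality of Lemma \ref{lem-index}(ii), whose assumptions have just been checked.
\end{proof}

\begin{expl}
Let $E$ be an elliptic curve. For the quotient $E^g\to(\PP^1)^g$, both $\cA$ and $\cB$ are the algebra of diagonal matrices, and the two inequalities are equalities. For $A=\{x_1+x_2+x_3=0\}\subset E^3$ and the quotient $A\to A/\mathfrak S_3=\PP^2$, we have $\cA=\bigoplus_p\End(\bigwedge^pV^*)$. Its dimension is $1+4+1=6=d$.
\end{expl}

\section{Morphisms with a ramification divisor}\label{sec-ramified}

As $Y$ is normal and $f$ is finite, the complement of $f^{-1}(Y_{\mathrm{reg}})$ in $A$ has codimension at least $2$. The \textit{ramification divisor} $R\subset A$ is the closure of the divisor of the Jacobian determinant of $f$ on this open set. We say that $f$ is \textit{ramified} if $R\neq 0$. We have $R\sim-f^*K_Y$ as Weil divisors.

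\subsection{The ample case}

\begin{prop}\label{prop-ample}
If $R$ is ample, then $d\geqslant\beta(A)$.
\end{prop}

\begin{proof}[Idea of proof]
Near $R$, the sheets of $f$ are permuted by reflections whose mirrors are tangent to $R$. If $R$ is ample, no direction lies in all the mirrors. This forces $\cA$ to contain full matrix algebras on exterior powers, much as in Steinberg's theorem on the exterior powers of a reflection representation.
\end{proof}

\begin{proof}
For $X\in\End V$, let $\partial X$ be the derivation of $\cF$ that maps $\ell\in V^*$ to $\ell\circ X$. We have $[\partial X,\partial X']=\partial[X',X]$ and $\partial(X^\dagger)=(\partial X)^\dagger$. Therefore,
$$\fg=\{X\in\End V:\partial X\in\cA\}$$
is a Lie subalgebra stable under $\dagger$. We can thus choose an orthogonal decomposition $V=V_1\oplus\cdots\oplus V_k$ into irreducible $\fg$-modules. Set $n_j=\dim V_j$.

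\textbf{Step A: reflections.} Let $D$ be an irreducible component of $R$. At each point $x$ of a dense Zariski open subset $D^\circ\subset D$, there are local analytic coordinates in which
$$f(z)=(z_1^e,z_2,\dots,z_g),\qquad D=\{z_1=0\},\qquad e\geqslant 2.$$
Let $\zeta=e^{2i\pi/e}$ and $\tau(z)=(\zeta z_1,z_2,\dots,z_g)$. The differential of $\tau$ at $x$ is $s_x=1+(\zeta-1)r_x$, where $r_x$ is the rank one projector with kernel $T_xD$ and image $\ker df_x$.

The map $s_x$ is the limit of $M(z,\tau z)$ when $z\in U$ tends to $x$. By Proposition \ref{prop-algebra}, $\widehat{s_x}\in\cA$. In a basis that diagonalizes $r_x$, we see that $\widehat{s_x}=1+(\zeta-1)\partial r_x$. Hence $r_x\in\fg$.

By Lemma \ref{lem-projector}, $r_x$ is supported on a single summand $V_j$, and $\End V_j\subset\fg$. As $D^\circ$ is connected and $r_x$ is continuous in $x$, the index $j=j(D)$ depends only on $D$.

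\textbf{Step B: the summands are abelian subvarieties.} Let $S_D=\bigcap_{x\in D^\circ}T_xD$. A constant vector field tangent to $D^\circ$ has a flow that preserves $D$. Thus $S_D$ is the Lie algebra of the stabilizer of $D$ in $A$. An ample divisor has a finite stabilizer, so $\bigcap_DS_D=0$.

Set $V^j=\bigoplus_{i\neq j}V_i$. By Step A, $V^{j(D)}\subset S_D$. Every index $j$ is therefore of the form $j(D)$, since otherwise $V_j$ would lie in all the $S_D$. Moreover, the space $S^j=\bigcap_{j(D)=j}S_D$ contains $V^j$, and $S^j\cap V_j$ lies in all the $S_D$. Hence $S^j=V^j$.

Each $V^j$ is thus the Lie algebra of an abelian subvariety, and so is $V_j=\bigcap_{i\neq j}V^i$. It follows that $A$ is isogenous to a product of abelian varieties of dimensions $n_1,\dots,n_k$.

\textbf{Step C: the dimension count.} We have shown that $\fg$ contains $\bigoplus_j\End V_j$. Under this Lie algebra,
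$$\cF=\bigoplus_{p_1,\dots,p_k}\ {\textstyle\bigwedge^{p_1}}V_1^*\otimes\cdots\otimes{\textstyle\bigwedge^{p_k}}V_k^*$$
is a sum of irreducible modules. They are pairwise non-isomorphic, since the center acts on them by distinct characters. By the density theorem, $\cA$ contains the direct sum of their endomorphism algebras. Proposition \ref{prop-algebra} gives
$$d\geqslant\dim\cA\geqslant\prod_{j=1}^k\sum_{p=0}^{n_j}\binom{n_j}{p}^2=\prod_{j=1}^k\binom{2n_j}{n_j}.$$
Finally, $\binom{2a+2b}{a+b}\geqslant\binom{2a}a\binom{2b}b$, so by Step B the last product is at least $\beta(A)$.
\end{proof}

On a simple abelian variety, every non-zero effective divisor is ample. We deduce the following.

\begin{coro}\label{coro-simple}
If $A$ is simple and $f$ is ramified, then $d\geqslant\binom{2g}g$.
\end{coro}

\subsection{Reduction to the ample case}

\begin{prop}\label{prop-ramified}
Assume that $f$ is ramified. Then there exist a non-zero abelian subvariety $B\subset A$, a surjective morphism $Y\to Y'$ onto a normal projective variety, and a finite surjective morphism $f':A/B\to Y'$ such that
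$$d\geqslant\beta(B)\cdot\deg f'.$$
\end{prop}

\begin{proof}
\textbf{Step A: an invariant class.} The class $[R]$ is a non-zero semi-positive Hermitian form on $V$. Its kernel $V_0$ is the Lie algebra of an abelian subvariety. Its orthogonal complement $V_B$ with respect to $L$ is the Lie algebra of a non-zero abelian subvariety $B$, and the projection $V\to V_0$ along $V_B$ belongs to $\End(A)\otimes\QQ$. See \cite[Chapters 3 and 5]{BL}. The restriction of $[R]$ to $B$ is ample.

On the normal variety $Z$, the Cartier divisor $\pi^*R$ is linearly equivalent to the $G$-invariant Weil divisor $-(f\pi)^*K_Y$. Its class is thus $G$-invariant, \textit{i.e.} $[R]\in\cB$. Choose orthonormal coordinates in which $[R]=\frac i2\sum\lambda_jdz_j\wedge d\bar z_j$. As elements of $\End\cF$, and up to the factor $\frac i2$, the classes $L$ and $[R]$ are the identity of $V^*$ and the diagonal endomorphism $(\lambda_j)$ of $V^*$. Since $\cB$ is an algebra, it contains the spectral projector of the latter for the eigenvalue $0$. In other words,
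$$\Pi=\frac i2\sum_{\lambda_j=0}dz_j\wedge d\bar z_j\in\cB.$$
The class $\Pi$ is the pull-back of $L$ by the projection onto $V_0$. It is rational and semi-positive, with kernel $V_B$. A positive multiple of $\Pi$ is therefore the pull-back of an ample class by $q:A\to A'=A/B$.

\textbf{Step B: descending the fibration.} Let $Z\to Z'\to A'$ be the Stein factorization of $q\pi$. A curve in $Z$ is contracted in $Z'$ if and only if it has degree zero against $\pi^*\Pi$. This class is $G$-invariant, so $G$ permutes the fibers of $Z\to Z'$, and its action descends to $Z'$ by the rigidity lemma.

As $q$ has connected fibers, the finite morphism $Z'/H\to A'$ is an isomorphism. Set $Y'=Z'/G$. We get a finite surjective morphism $f':A'\to Y'$, and a surjective morphism $h:Y\to Y'$ with connected fibers, such that $hf=f'q$.

\textbf{Step C: the degree on the fibers.} Let $y\in Y'$ be a general point. The fiber $Y_y$ is normal and irreducible, $Y_y\setminus Y_{\mathrm{reg}}$ has codimension at least $2$ in it, and $h$ is smooth along $Y_y\cap Y_{\mathrm{reg}}$. Furthermore, $y$ is a smooth point of $Y'$ over which $f'$ is \'etale. For each $t\in f'^{-1}(y)$, the fiber $A_t=q^{-1}(t)$ is a translate of $B$, and $f$ restricts to a finite surjective morphism $f_t:A_t\to Y_y$. Counting the preimages of a general point of $Y_y$, we get
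$$d=\sum_{t\in f'^{-1}(y)}\deg f_t.$$
Along $A_t\cap f^{-1}(Y_{\mathrm{reg}})$, the Jacobian determinant of $f$ is the product of those of $f_t$ and $f'$. The ramification divisor of $f_t$ is thus $R|_{A_t}$, which is ample. By Proposition \ref{prop-ample}, each of the $\deg f'$ terms of the sum is at least $\beta(B)$.
\end{proof}

\section{Morphisms without a ramification divisor}\label{sec-etale}

\subsection{Finding an element of small age}

We use the Reid-Tai criterion \cite{Rei,Tai} in the following form. If a finite subgroup of $GL(V)$ contains no pseudo-reflection, and all its non-trivial elements have age at least $1$, then the quotient of $V$ has canonical singularities.

\begin{lem}\label{lem-RT}
Assume that $g\geqslant 1$, that $R=0$, and that $Y$ is rationally connected. Then $Z$ is an abelian variety isogenous to $A$. The group $G_0\subset GL(V)$ of linear parts of elements of $G$ has order at most $d$. It contains an element $s\neq 1$ of age less than $1$ which is not a pseudo-reflection.
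\end{lem}

\begin{proof}
The morphism $f$ is \'etale over $Y_{\mathrm{reg}}$, and so is its Galois closure. By purity of the branch locus, $\pi:Z\to A$ is \'etale. Thus, for a suitable choice of origin, $Z$ is an abelian variety, $\pi$ is an isogeny, and $H$ acts by translations. The group $G$ acts by affine maps, and $|G_0|\leqslant[G:H]=d$.

The action of $G$ is free in codimension one. Hence its stabilizers contain no pseudo-reflection, and $|G|K_Y\sim 0$. If $Y$ had canonical singularities, its resolutions would carry a non-zero pluricanonical form. This is impossible, as they are rationally connected of positive dimension. By the Reid-Tai criterion, some stabilizer contains a non-trivial element of age less than $1$.
\end{proof}

\subsection{The induction step}

\begin{prop}\label{prop-etale}
Under the assumptions of Lemma \ref{lem-RT}, there exist an integer $b\geqslant 1$, an abelian variety $A'$ of dimension $g-b$, a surjective morphism $Y\to Y'$ onto a normal projective variety, and a finite surjective morphism $f':A'\to Y'$ such that
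$$d\geqslant\delta(b)\cdot\deg f'.$$
\end{prop}

\begin{proof}
Let $s_1,\dots,s_l$ be the conjugates in $G_0$ of the element $s$ of Lemma \ref{lem-RT}, and let $N$ be the subgroup that they generate. The abelian subvariety $B=\sum_j(s_j-1)Z$ is stable under $G_0$ and has dimension $b\geqslant 1$. By Lemma \ref{lem-group}, $|N|\geqslant\delta(b)$.

The group $G$ acts on $Z/B$. Let $Y'$ be the quotient, onto which $Y$ maps. Let $A'$ be the quotient of $Z/B$ by the elements of $G$ that act on it as translations. The degree of $f':A'\to Y'$ is the order of the image of $G_0$ in $GL(\mathrm{Lie}(Z/B))$. Since $N$ has trivial image, $\deg f'\leqslant|G_0|/|N|\leqslant d/\delta(b)$.
\end{proof}

\section{Minimal degrees and extremal examples}

\subsection{The Ueno-Campana varieties}

For $m\in\{2,3,4,6\}$, let $E_m$ be an elliptic curve with a faithful action of $\mu_m$ by group automorphisms. We let $\mu_m$ act diagonally on $E_m^n$. The quotient
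$$X_{n,m}=E_m^n/\mu_m$$
is rationally connected for $n<m$. This follows from \cite{KL}, see also \cite{COV}. In particular, the five varieties
$$X_{1,2},\quad X_{2,3},\quad X_{3,4},\quad X_{4,6},\quad X_{5,6}$$
are rationally connected, and the one of dimension $n$ is the image of an abelian variety by a morphism of degree $\delta(n)$.

\subsection{The minimal degree in each dimension}

\begin{theo}\label{theo-main}
A morphism from an abelian variety of dimension $g$ onto a rationally connected projective variety of dimension $g$ has degree at least $\delta(g)$. For every $g$, this value is attained.
\end{theo}

\begin{proof}
We prove the lower bound by induction on $g$, the case $g=0$ being trivial. Let $f:A\to Y$ be such a morphism, with $g\geqslant 1$. It is finite, and we may assume that $Y$ is normal.

If $f$ is ramified, we apply Proposition \ref{prop-ramified} and set $b=\dim B$. By Lemma \ref{lem-delta}, $\beta(B)\geqslant 2^b\geqslant\delta(b)$. If $f$ is not ramified, we apply Proposition \ref{prop-etale}. In both cases we get $b\geqslant 1$ and a finite morphism $f'$ from an abelian variety of dimension $g-b$ onto a variety $Y'$, with $\deg f\geqslant\delta(b)\deg f'$. The variety $Y'$ is rationally connected, being an image of $Y$. By induction and Lemma \ref{lem-delta},
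$$\deg f\geqslant\delta(b)\delta(g-b)\geqslant\delta(g).$$

To attain the bound, write $g=5q+r$. Take the product of $q$ copies of $E_6^5\to X_{5,6}$ and, if $r\neq 0$, of the above morphism of dimension $r$. Its target is rationally connected and its degree is $6^qc_r=\delta(g)$.
\end{proof}

\begin{rem}
The threefold $X_{3,4}$ is rational \cite{CT}. If we only allow rational targets, the minimal degree in dimension $g$ thus lies between $6^{g/5}$ and $4^{\lceil g/3\rceil}$.
\end{rem}

\subsection{The bound for a given abelian variety}

\begin{theo}\label{theo-given}
Assume that each simple factor of $A$ either has dimension at least $6$, or has an endomorphism algebra with totally real center. Then a finite morphism from $A$ onto a rationally connected projective variety has degree at least $\beta(A)$.
\end{theo}

\begin{proof}
We first show that such a morphism is ramified if $g\geqslant 1$. Otherwise, let $s$ be given by Lemma \ref{lem-RT}, and let $C=(s-1)Z$. Applying Lemma \ref{lem-age} with $m$ the order of $s$, we get $\dim C\leqslant 5$. The simple factors of $C$ are factors of $A$, so the center of $\End(C)\otimes\QQ$ is a product of totally real fields.

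The character of an irreducible complex representation of this algebra is a reduced trace followed by a real embedding. It therefore takes real values. Hence the eigenvalues of $s$ on $\mathrm{Lie}(C)$, none of which is $1$, are stable under complex conjugation, and the age of $s$ is $\frac12\dim C$. This forces $\dim C=1$. Then $s$ is a pseudo-reflection, a contradiction.

We can thus apply Proposition \ref{prop-ramified}. The quotient $A/B$ satisfies the assumption of the theorem, and $Y'$ is rationally connected. By induction on the dimension,
$$d\geqslant\beta(B)\beta(A/B)=\beta(A).$$
\end{proof}

\begin{expl}
An elliptic curve is a double cover of $\PP^1$. A very general $(1,3)$-polarized abelian surface is a cover of $\PP^2$ of degree $6=\binom42$. The bound $\beta(A)$ is thus attained for every product of such curves and surfaces. We do not claim that it is optimal for simple abelian varieties of higher dimension.
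\end{expl}

\begin{rem}\label{rem-rational}
For a dominant rational map $A\dashrightarrow Y$, the operator $a\mapsto\int_\Gamma M^*a\,d\nu$ is still defined. However, it need not be idempotent nor fix a polarization, so Lemma \ref{lem-index} does not apply. Theorem \ref{theo-given} is in fact false for rational maps: by \cite{HJY}, every principally polarized abelian surface has a rational map of degree $3$ to $\PP^2$, whereas $\beta(A)\geqslant 4$.
\end{rem}

\end{document}
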